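\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sy}{\mathbb S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\m}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\title{The Solution Sets of the Deterministic and Stochastic Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Variational methods describe the solutions of an evolution equation as the zeros of a non-negative functional. We determine what the set of solutions can be for the three-dimensional Navier--Stokes equations. A space is homeomorphic to the set of all suitable Leray--Hopf solutions of some Cauchy problem with force in $L^1_tL^2_x$ if and only if it is a cell-like compact metrizable space. When a smooth additive noise is present, the laws of the local martingale solutions can form any metrizable Choquet simplex, and the deterministic and stochastic solution sets can be prescribed independently for the same force. In particular, an arbitrarily small noise can restore uniqueness, and it can also destroy it. The examples all come from one theorem: every continuous random recursion on cubes, started in the infinite past, is isomorphic to a Navier--Stokes problem.
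\end{abstract}

\section{Introduction}

Self-dual variational calculus \cite{G} produces solutions as the points where a non-negative functional vanishes. Boroushaki and Ghoussoub \cite{BG} proposed to extend it to stochastic equations by minimizing over It\^o spaces of adapted processes. Their examples are monotone equations and the two-dimensional Navier--Stokes system, where additive noise leads to a single solution. In dimension three uniqueness fails, and two questions come before any variational resolution. What can the set of all solutions look like? What does noise do to it?

We consider these questions for
\begin{equation}\label{SNS}
\begin{cases}
du+(u\cdot\nabla u+\nabla p)\,dt=(\Delta u+f)\,dt+B(t)\,dW(t),\quad \dv u=0 &\text{on }(0,1]\times\R^3,\\
u(0)=u_0,
\end{cases}
\end{equation}
where $f\in L^1_tL^2_x$ and $B$ are deterministic and $W$ is a real Wiener process. A non-empty compact metrizable space is \emph{cell-like} if, once embedded in a Banach space or in the Hilbert cube, it contracts to a point inside each of its neighborhoods. This does not depend on the embedding \cite{La}. Balls, the Hilbert cube and the pseudo-arc are cell-like, while a circle is not. We prove the following.
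\begin{itemize}
\item For $B=0$, the spaces that occur as the set of all suitable Leray--Hopf solutions are exactly the cell-like ones (Theorem \ref{det}).
\item Given a cell-like space $K$ and a metrizable Choquet simplex $\Sigma$, there are a force $f$ and a smooth coefficient $B$ with two properties. Without noise, the Leray--Hopf solutions starting from rest form a copy of $K$. With the noise $\eps B\,dW$, for any $\eps\ne0$, the laws of the martingale solutions up to a positive stopping time form a copy of $\Sigma$ (Theorem \ref{sto}).
\end{itemize}
Thus there is no implication, in either direction, between uniqueness with noise and uniqueness without it. Our force is singular at $t=0$, and $B$ depends on time and is built together with $f$. We do not determine which sets occur when $f=0$, or for a given autonomous noise.

Non-uniqueness of Leray--Hopf solutions was predicted by Jia and \v{S}ver\'ak \cite{JS} and proved, with a force, by Albritton, Bru\'e and Colombo \cite{ABC1}. Their unstable vortex is the one deep input below. The force was removed by Hou, Wang and Yang \cite{HWY}, and Hou, Qin, Song and Zhang \cite{HQSZ} obtained a continuum of suitable solutions. Forced stochastic versions are due to Bru\'e, Jin, Li and Zhang \cite{BJLZ} and to Hofmanov\'a, Zhu and Zhu \cite{HZZ}; see \cite{Fl} for the question of regularization by noise. These works exhibit some of the solutions. To identify a solution set one must also show that there are no others, and to our knowledge this had not been done in any case of non-uniqueness. In the other direction, Aronszajn \cite{Ar} showed that the solution sets of ordinary differential equations are what is now called cell-like. Kloeden and Valero \cite{KV} proved weak connectedness of the attainable sets of the Navier--Stokes equations.

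To explain the method, take a continuous $F:[0,1]\to[0,1]$ and the recursion
\[
x_{k-1}=F(x_k),\qquad k\ge1 .
\]
It starts at $k=\infty$ and has no initial condition, like the equations of Tsirelson and Yor \cite{Yor}. We store $x_k$ in a weak flow at time $2^{-k}$. A tiny unstable vortex, switched on briefly at a point, measures the ambient velocity there and amplifies it. It leaves behind a quadrupole whose strength is a nonlinear function of the measurement. We call this a \emph{gate}. A finite network of gates approximates $F$, and it costs almost no energy. The energy inequality then confines \emph{every} Leray--Hopf solution to the regime where the network operates correctly. An argument of Brown \cite{Br} turns the approximations into an exact homeomorphism. The idea of making a fluid compute is Tao's \cite{Tao}; see \cite{OA} for computation by a single smooth forced flow.

In Section \ref{elements} we gather the background. In Section \ref{gates} we construct the gates, and in Section \ref{networks} we assemble them into networks. Section \ref{main} contains the isomorphism theorem. It is applied to the deterministic equations in Section \ref{appdet} and to additive noise in Section \ref{appsto}.

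\section{Elements of the Navier--Stokes theory}\label{elements}

We write $\PP$ for the Leray projection, $\cH=H^4_\sigma(\R^3)$, $D$ for the open unit ball of $\R^3$, and $a\odot b=\frac12(a\otimes b+b\otimes a)$. The space of traceless symmetric matrices is $\Sy$, and $[F]\in\Sy$ is the traceless part of $\int F\,dy$. For a divergence-free $\bar u$ we put
\[
f[\bar u]=\partial_t\bar u-\Delta\bar u+\dv(\bar u\otimes\bar u).
\]

\subsection{Leray--Hopf solutions}

Our coefficients $B$ will be smooth, so $z(t)=\int_0^tB\,dW$ is defined for every continuous path $W$ by integration by parts.

\begin{dfn}
A Leray--Hopf solution of \eqref{SNS} on $[0,T]$ is a distributional solution $u\in C_w([0,T];L^2_\sigma)\cap L^2(0,T;H^1)$ with $u(0)=u_0$, such that $v=u-z$ satisfies
\[
\tfrac12\|v(t)\|_2^2+\int_r^t\langle\nabla u,\nabla v\rangle\le\tfrac12\|v(r)\|_2^2+\int_r^t\big(\langle f,v\rangle+\langle u\cdot\nabla v,z\rangle\big)
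\]
for $r=0$ and almost every $r$, and for all $t\ge r$. When $B=0$, it is suitable if it also satisfies the local energy inequality.
\end{dfn}

On intervals where $z$ is constant, this is Leray's energy inequality for $u$. For adapted $u$, It\^o's product rule turns it into the usual stochastic energy inequality. We call a solution \emph{strong} where it is continuous with values in $H^1$.

We use the following classical facts freely \cite{LR}. Bounded mild solutions of finite energy are strong. A Leray--Hopf solution which is strong on some interval agrees with its strong continuation as long as the latter exists. Finally, suppose that $f=0$, that $z$ is small, and that the datum is small in $H^1$ or in $L^2\cap L^\infty$. Then a strong solution exists for a unit time, lies in $\cH$ at positive times, depends in a Lipschitz way on the datum, and differs from the linear solution by a quadratically small amount.

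\subsection{Similarity variables and quadrupoles}

Let $K_t$ be the kernel of $e^{t\Delta}\PP\dv$ acting on symmetric tensors. For $M\in\Sy$,
\[
\widehat{K_tM}(\xi)=i e^{-t|\xi|^2}P_\xi M\xi,\qquad K_0(x)M=\nabla(M:\nabla^2)\frac1{4\pi|x|}\quad(x\neq0),
\]
where $P_\xi$ is the projection onto $\xi^\perp$. Moreover $|\partial_t^i\nabla^jK_t(x)|\le C(\sqrt t+|x|)^{-4-2i-j}$. Since $|\xi|^2$ is irreducible and does not divide $\xi\cdot M\xi$,
\begin{equation}\label{nonzero}
w\cdot K_tM\not\equiv0\qquad\text{for all }t\ge0,\ w\in\R^3\setminus\{0\},\ M\in\Sy\setminus\{0\}.
\end{equation}

In the variables $s=\log t$, $y=x/\sqrt t$, with velocities multiplied by $\sqrt t$, the heat equation has generator $\cL=\Delta+\frac12(1+y\cdot\nabla)$. A perturbation $V$ of a forced flow $U$ solves
\begin{equation}\label{pert}
\partial_sV=\cL V-\PP\dv(2U\odot V+V\otimes V).
\end{equation}
Put $q(M)=K_1M$. Let $X$ be the Banach space of divergence-free fields $V$ for which there is a matrix $\m(V)\in\Sy$, necessarily unique, such that
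\[
\|V\|=|\m(V)|+\sup_{t\ge0,\,y}\,(1+t)^{1/4}(\sqrt{1+t}+|y|)^4\,\big|e^{t\Delta}\big(V-q(\m(V))\big)(y)\big|<\infty .
\]
For symmetric tensors let $\|F\|_Y=\sup(1+|y|)^4|F(y)|$. Then $\|U\odot V\|_Y\le C\|U\|_\infty\|V\|$ and $\|V\|_\infty\le C\|V\|$. The next lemma is a form of the classical far-field asymptotics \cite{DS}.

\begin{lem}\label{heat}
We have $e^{s\cL}q(M)=e^{-3s/2}q(M)$ and $\|e^{3s/2}e^{s\cL}V-q(\m(V))\|\le e^{-s/4}\|V\|$. Moreover
\[
\|e^{s\cL}\PP\dv F\|\le C(1+s^{-1/2})e^{-3s/2}\|F\|_Y,\qquad \m(e^{s\cL}\PP\dv F)=e^{-3s/2}[F].
\]
\end{lem}
\begin{proof}
The first two claims follow from $e^{s\cL}V=\sqrt t\,(e^{(t-1)\Delta}V)(\sqrt t\,\cdot)$, where $t=e^s$. They reduce the others to $s\le1$. After rescaling, we must then show that for $\|F\|_Y\le1$ and $r\le1$ the field $K_r*F$ has moment $[F]$ and norm at most $Cr^{-1/2}$.

For $t\le1$ we have $|K_{r+t}*F|\le Cr^{-1/2}(1+|y|)^{-4}$. For $t\ge1$ put $\rho=\sqrt t+|y|$, and write
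\[
K_{r+t}*F(y)-K_{1+t}(y)[F]=\int\big(K_{r+t}(y-y')-K_{1+t}(y)\big)F(y')\,dy'.
\]
On $\{|y'|\le\rho/2\}$ the bracket is at most $C(1+|y'|)\rho^{-5}$, which contributes $C\rho^{-5}\log(1+\rho)$. The remaining region contributes $C\rho^{-4}(\|K_{r+t}\|_1+\rho^{-1})\le C\rho^{-4}t^{-1/2}$.
\end{proof}

In particular, along solutions of \eqref{pert},
\begin{equation}\label{moment}
\frac{d}{ds}\Big(e^{3s/2}\m(V)\Big)=-e^{3s/2}[2U\odot V+V\otimes V].
\end{equation}

\subsection{An unstable vortex}

\begin{thm}[{\cite{ABC1}; \cite[\S2.1]{ABC2}}]
There is a divergence-free $\bar U\in C_c^\infty(\R^3)$ such that the operator $V\mapsto\cL V-2\PP\dv(\bar U\odot V)$ on $L^2_\sigma$ has an eigenvalue of maximal real part $a\ge10$. Its semigroup $S(s)$ maps $L^2_\sigma$ boundedly into $H^2$ for $s>0$.
\end{thm}

\begin{lem}\label{growth}
There is an integer $p\geq0$ such that, with $\gamma(s)=(1+s)^pe^{as}$, we have $\|S(s)\|\le C\gamma(s)$ both on $L^2_\sigma$ and on $X$. Along some sequence of integers $m\to\infty$, the operators $\gamma(m)^{-1}S(m-s)$ converge in norm on $L^2_\sigma$ to a non-zero limit $\Pi_s$, for every $s\ge0$.
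\end{lem}
\begin{proof}
On $L^2_\sigma$ we have $\|e^{s\cL}\|\le e^{-s/4}$. The map $V\mapsto e^{s\cL}\PP\dv(\bar U\odot V)$ is compact for $s>0$, so $S(s)-e^{s\cL}$ is compact. By the spectral theory of quasi-compact semigroups \cite[\S V.3]{EN}, $S(s)$ is a finite sum of terms $s^je^{\lambda s}\Pi_{\lambda,j}$ with $\operatorname{Re}\lambda=a$, up to a remainder of smaller exponential order. Let $p$ be the largest power that occurs, and choose the sequence so that $e^{im\operatorname{Im}\lambda}\to1$ for each $\lambda$. The bound on $X$ follows from $\|S(s)V\|_\infty\le C\gamma(s)\|V\|$, Duhamel's formula and Lemma \ref{heat}.
\end{proof}

\section{From an unstable vortex to a gate}\label{gates}

\subsection{The response to a uniform flow}

All flows $U$ in this section are smooth, divergence-free and compactly supported in $y$, unless stated otherwise. A \emph{gate} consists of two of them:
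\begin{itemize}
\item $U_{\rm in}(s)$, $0\le s\le1$, which vanishes near $s=0$ and equals $\bar U$ near $s=1$;
\item $U_{\rm out}(s)$, $s\ge0$, which equals $\bar U$ near $s=0$ and vanishes for $s\ge s_*$.
\end{itemize}
Let $U_m(s)$ equal $U_{\rm in}(m+s)$ on $[-m,1-m]$, $\bar U$ on $[1-m,0]$, and $U_{\rm out}(s)$ for $s\ge0$. Given $h\in\mathbb C^3$, put $h_m(s)=e^{(m+s)/2}h/\gamma(m)$, which is a uniform flow written in similarity variables. We consider
\begin{equation}\label{gate}
\partial_sV=\cL V-\PP\dv\big(2U_m\odot V+V\otimes V+2h_m\odot U_m\big),\qquad V(-m)=0 .
\end{equation}
Introduce the weights
\[
\varpi(s)=\begin{cases}\gamma(m+s)/\gamma(m),&s\le0,\\ e^{-3s/2},&s\ge0,\end{cases}
\qquad\qquad \vartheta(s)=e^{-|s|/4}+e^{-(m+s)/4}.
\]

\begin{lem}\label{linear}
If $\|F(s)\|_Y\le\varpi(s)\vartheta(s)$, then the solution of $\partial_sV=\cL V-\PP\dv(2U_m\odot V+F)$, $V(-m)=0$, satisfies $\|V(s)\|\le C\varpi(s)$, with $C$ independent of $m$.
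\end{lem}
\begin{proof}
By Lemmas \ref{heat} and \ref{growth}, the propagator from time $r$ to time $s$, composed with $\PP\dv$, has norm at most $C(1+(s-r)^{-1/2})$ times
\[
\gamma(s-r)\quad(r\le s\le0),\qquad e^{-3s/2}\gamma(-r)\quad(r\le0\le s),\qquad e^{-3(s-r)/2}\quad(0\le r\le s).
\]
For $r\le s\le0$ we have $\gamma(s-r)\gamma(m+r)\le\gamma(m+s)\min(1+|r|,1+m+r)^p$. The last factor is absorbed by $\vartheta(r)$, and it remains to integrate in $r$.
\end{proof}

We have $\varpi\le\vartheta$, and $\|h_m\odot U_m\|_Y\le C|h|\varpi\vartheta$. So \eqref{gate} is solved by contraction in the norm $\sup_s\|V(s)\|/\varpi(s)$, for $|h|$ below a radius independent of $m$. The solution is holomorphic in $h$, and $\|V(s)\|\le C|h|\varpi(s)$. By Lemma \ref{heat}, there is a matrix $g_m(h)$ with
\begin{equation}\label{out}
\|e^{3s/2}V(s)-q(g_m(h))\|\le Ce^{-s/4}\qquad(s\ge0).
\end{equation}
By Montel's theorem, $g_m$ converges along a subsequence of the sequence in Lemma \ref{growth}. We fix such a subsequence as part of the gate, and call the limit $g$ its \emph{response}. It is an analytic map from a ball $\{|h|\le r\}$ of $\R^3$ into $\Sy$, with $g(0)=0$. Note that on $[0,s_*]$ the source $h_m$ tends to zero as $m\to\infty$.

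\subsection{Linear and nonlinear gates}

\begin{prop}\label{gateprop}
There are $E\in\Sy\setminus\{0\}$ and $c,h_*\in\R^3\setminus\{0\}$ with the following properties.
\begin{enumerate}
\item The map $h\mapsto(c\cdot h)E$ is a limit of positive multiples of derivatives $Dg(0)$ of responses.
\item Some gate has a response $g_*$ with $g_*(xh_*)=xM_1+x^2M_2+O(x^3)$, where $M_1\ne0$ and $M_2\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Below, a \emph{control} is a flow with compact support in $(s,y)$.

\emph{Step 1: the vortex is excited.} Let $v_m(s;h)$ be the part of $V$ that is linear in $h$. The vector $v_h=\gamma(m)v_m(1-m;h)$ depends only on $U_{\rm in}$ and $h$. Since $2\dv(h\odot\bar U)=h\cdot\nabla\bar U$, Lemma \ref{growth} gives, in $L^2$,
\[
v_m(0;h)\longrightarrow\phi_h:=\Pi_1v_h-\int_1^\infty e^{s/2}\,\Pi_s(h\cdot\nabla\bar U)\,ds .
\]
Fix $h\neq0$. Take $U_{\rm in}$ to be a small control concentrated near $s=1$, followed by a much shorter transition to $\bar U$. Then the direction of $v_h$ approximates that of $h\cdot\nabla U_0$, for any prescribed divergence-free $U_0\in C_c^\infty$. Such fields are dense in $L^2_\sigma$, and $\Pi_1\ne0$. With the transition alone, $v_h$ is as small as we wish. So $\Pi_1v_h$ takes more than one value, and we fix $U_{\rm in}$ with $\phi_h\ne0$.

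The convergence also holds in $X$. Indeed,
\[
v_m(0)=-2\int_{-m}^0e^{-s\cL}\PP\dv\big(U_m\odot(v_m+h_m)\big)\,ds .
\]
The tensor here is $O(e^{as})$ and is supported in a fixed ball. On bounded tensors supported in that ball, $e^{-s\cL}\PP\dv$ is compact with values in $X$. Hence $v_m(0)$ is precompact in $X$.

\emph{Step 2: a non-zero moment.} Let $U_{\rm out}$ begin with a short transition to zero, after which the linear signal is still some $\phi\neq0$. By \eqref{moment}, appending a control $\eps U$ replaces the normalized moment $\m(\phi)$ by
\begin{equation}\label{var}
\m(\phi)-2\eps\int e^{3s/2}[U\odot e^{s\cL}\phi]\,ds+O(\eps^2).
\end{equation}
If $[U_0\odot\phi]$ vanished for all divergence-free $U_0$, then $N\hat\phi(\xi)$ would be parallel to $\xi$ for all $N\in\Sy$, which forces $\phi=0$. So we can arrange that $\Gamma:=Dg(0)\ne0$.

\emph{Step 3: rank one.} After a long pause, the linear signal is close to a multiple of $q(\Gamma h)$, by Lemma \ref{heat}. Appending a pause and a control therefore multiplies $\Gamma$ on the left by an endomorphism of $\Sy$, up to an arbitrarily small error. Let $\mathcal K$ be the closed semigroup generated by these endomorphisms and the positive scalars. For $T\in\mathcal K$, the map $T\Gamma$ is a limit of positive multiples of derivatives of responses.

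By \eqref{var}, $\mathcal K$ contains $I-\eps A_U+O(\eps^2)$, where $A_UM=2\int[U\odot q(M)]\,ds$. It therefore contains $e^{A}$ for every $A$ in the linear space $\{A_U\}$. Let $b\perp k$. Approximating the plane wave $b\sin(k\cdot y)$ boundedly and pointwise shows that this space contains
\[
A_{b,k}M=\text{the traceless part of }b\odot P_kMk .
\]
Since $A_{b,k}^2=0$, we have $\rho^{-1}(I+\rho A_{b,k})\in\mathcal K$ for all $\rho>0$, so $A_{b,k}\in\mathcal K$. In any orthonormal frame,
\[
A_{e_1,e_3}A_{e_3,e_1}M=\tfrac12M_{12}\,e_1\odot e_2 .
\]
Choose the frame so that $h\mapsto(\Gamma h)_{12}$ is a non-zero functional $c\cdot h$. This proves (1), with $E=e_1\odot e_2$.

\emph{Step 4: nonlinearity.} Take $h=xh_*$, with $h_*$ a suitable multiple of $c$. By Step 3, followed by a long pause and a shift of time, we may assume that
\[
V(0)=x\phi_m+x^2\phi_m'+O(x^3).
\]
Here $\phi_m$ converges to a field as close to $\phi:=q(E)$ as we wish, and $\phi'_m$ is bounded in $X$. We know nothing else about $\phi_m'$, so we choose a control that does not see it.

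Append $\eps U$, where $U=\chi(s)U_0(y)$ and $0\le\chi\not\equiv0$. Write $V=xv_1+x^2v_2+\cdots$ and put $N=e_1\odot e_3$. By \eqref{moment}, up to terms that vanish as $m\to\infty$, the derivative at $\eps=0$ of the coefficient of $x^2$ in $N:g_m$ is
\begin{equation}\label{deriv}
-2\int_0^\infty e^{3s/2}\big(\langle NU,v_2\rangle+\langle Nv_1,\partial_\eps v_1\rangle\big)\,ds .
\end{equation}
Consider first the shear $U_0=k^{-1}\sin(ky_3)e_1$. Then $NU_0$ is a gradient, so the first term vanishes. When $v_1(0)=\phi$, we have $v_1=e^{-3s/2}\phi$. In Fourier variables one checks that
\[
\int_0^\infty\langle N\phi,e^{s\cL}w\rangle\,ds=\tfrac12\langle N\phi,(-\Delta)^{-1}w\rangle .
\]
So the second term is a non-zero multiple of
\[
J_k=\big\langle(-\Delta)^{-1}\PP N\phi,\ U_0\cdot\nabla\phi+\phi\cdot\nabla U_0\big\rangle .
\]
Both $(-\Delta)^{-1}\PP N\phi$ and $(1+|y|)\nabla\phi$ lie in $L^2$. Hence $J_k$ converges, as $k\to0$, to the value $J_0$ given by $U_0=y_3e_1$.

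Write $\hat\phi=iw$ and $\theta=\xi/|\xi|$. Using $\xi\cdot\partial_3w=-w_3$ and one integration by parts,
\begin{align*}
(2\pi)^3J_0&=\int|\xi|^{-2}P_\xi Nw\cdot(-\xi_1\partial_3w+w_3e_1)\,d\xi\\
&=\int|\xi|^{-2}\big((\tfrac12-\theta_1^2)w_3^2-2\theta_1\theta_3w_1w_3\big)\,d\xi .
\end{align*}
Now $w_1=|\xi|e^{-|\xi|^2}\theta_2(\frac12-\theta_1^2)$ and $w_3=-|\xi|e^{-|\xi|^2}\theta_1\theta_2\theta_3$. By symmetry in the three coordinates,
\[
(2\pi)^3J_0=3\int(\tfrac12-\theta_1^2)\,\theta_1^2\theta_2^2\theta_3^2\,e^{-2|\xi|^2}d\xi=\frac12\int\theta_1^2\theta_2^2\theta_3^2\,e^{-2|\xi|^2}d\xi>0 .
\]

Fix $k$ with $J_k\neq0$, and then take $\lim\phi_m$ close enough to $\phi$. Cut off a vector potential of $U_0$ at a large radius. Since $|v_1|+|v_2|\le C(1+|y|)^{-4}$, the quantity \eqref{deriv} stays away from zero, uniformly for large $m$. The second derivative in $\eps$ is bounded. So for a small fixed $\eps$, the gates with and without the control $\eps U$ have different coefficients $M_2$. Both have $M_1\ne0$, and one of them satisfies (2).
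\end{proof}

\section{Lifting gates to networks}\label{networks}

\begin{dfn}\label{real}
Let $\mathcal O\subset\cH$ be bounded. A map $T:\mathcal O\to\cH$ is realizable in time $\sigma$ if the following holds for every $\eps>0$ and all sufficiently small $\delta>0$. There is a constant $L$ such that, for some arbitrarily small values of $\delta'>0$, there is a divergence-free $\bar u\in C_c^\infty((0,\sigma)\times D)$ satisfying:
\begin{enumerate}
\item $\|f[\bar u]\|_{L^1L^2}\le\eps$;
\item for $v\in\mathcal O$, the solution $u$ with force $f[\bar u]$, no noise, and datum $\delta'v$ is strong on $[0,\sigma]$;
\item the map $v\mapsto\delta^{-1}u(\sigma)\in\cH$ is $L$-Lipschitz and uniformly within $\eps$ of $T$.
\end{enumerate}
\end{dfn}

Realizability is preserved by uniform limits, and by multiplying the argument or the value by a positive constant. It is also preserved by composition, provided the outer map is Lipschitz and realizable on a uniform neighborhood of the range of the inner one. To see this, realize the outer map first, with $\delta'$ small enough to serve as the $\delta$ of the inner map.

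\subsection{One layer}

Given a gate, distinct points $x_1,\dots,x_n\in D$ and signs $\varsigma_i$, the \emph{layer at scale $\ell$} is
\[
\bar u=\sum_i\bar u_i,\qquad \bar u_i(t,x)=\frac{\varsigma_i}{\sqrt t}\,U_m\Big(\log\frac t{\ell^2},\ \varsigma_i\frac{x-x_i}{\sqrt t}\Big),
\]
with $U_m(s)=0$ for $s<-m$. It vanishes for $t\ge e^{s_*}\ell^2$. For small $\ell$ the supports are disjoint, and $\|f[\bar u]\|_{L^1L^2}\le Cn\ell^{1/2}$ uniformly in $m$.

\begin{prop}\label{layer}
For $0<\sigma\le1$ and any $R$, the map
\[
v\longmapsto\sum_iK_\sigma(\cdot-x_i)\,g\big(\varsigma_iv(x_i)\big)
\]
is realizable in time $\sigma$ on $\{\|v\|_{\cH}\le R,\ |v(x_i)|\le r/2\}$. It is realized by the layer at scale $\ell=\delta^{1/3}$.
\end{prop}
\begin{proof}
Put $\delta'=e^{m/2}/(\ell\gamma(m))$, which tends to zero as $m\to\infty$. Let $Z$ be the unforced solution with datum $\delta'v$. Then $\|Z\|_{\cH}\le C\delta'$ and
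\begin{equation}\label{Z}
|Z(t,x)-\delta'v(x_i)|\le C\delta'(t+|x-x_i|).
\end{equation}
We look for $u=Z+\bar u+\sum w_i$. Let $V_i$ be $w_i$ in the variables $s=\log(t/\ell^2)$, $y=(x-x_i)/\sqrt t$. Denote by $\tilde Z$ and $\tilde V_j$ the fields $Z$ and $w_j$ in the same variables.

Take $\varsigma_i=1$. The other sign follows by the reflection $V\mapsto-V(-\cdot)$, which changes $h$ to $-h$ and fixes $q(M)$. It suffices that each $V_i$ solve \eqref{gate} with $h=v(x_i)$, and with the additional tensor
\[
\mathcal E_i=2(\tilde Z-h_m)\odot U_m+2\tilde Z\odot V_i+2\sum_{j\ne i}\big(U_m+\mathbf 1_{H_{ij}}V_i\big)\odot\tilde V_j
\]
under the divergence. Here $H_{ij}$ is the half-space of points closer to $x_i$ than to $x_j$.

Assume $\|V_j\|\le C\varpi$ for all $j$, and let $t\le\sigma$.
\begin{itemize}
\item By \eqref{Z}, the first term has $Y$-norm at most $C\ell\varpi\vartheta$.
\item The second has norm at most $C\delta'\sqrt t\,\varpi\le C_\ell\,\delta'\varpi\vartheta$.
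\item On $H_{ij}$ we have $|\tilde V_j|\le Ct^2\varpi\le C\ell e^{s/2}\varpi$. So the last term has norm at most $C\ell\varpi\vartheta$.
\end{itemize}
The same bounds hold for the Lipschitz constants. By Lemma \ref{linear}, the coupled system is solved by contraction. Its solution is Lipschitz in $v$, uniformly in $m$. It differs from the solutions of \eqref{gate} by at most $C(\ell+C_\ell\delta')\varpi$.

Now use \eqref{out} at $t=\sigma/2$. Letting $m\to\infty$ and then $\ell\to0$, we get
\[
\ell^{-3}u(\sigma/2)=\sum_iK_{\sigma/2}(\cdot-x_i)\,g(\varsigma_iv(x_i))+o(1)\qquad\text{in }L^2\cap L^\infty .
\]
Small-data theory on $[\sigma/2,\sigma]$ gives the claim in $\cH$.
\end{proof}

By taking limits we may let the points $x_i$ coincide. Next, replace $v$ by $\eps v$, divide by $\eps$ and let $\eps\to0$. This replaces $g$ by $Dg(0)$. Signs and repetitions give rational weights, and Proposition \ref{gateprop}(1) applies. We conclude that every \emph{linear layer}
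\begin{equation}\label{linlayer}
v\longmapsto\sum_i\alpha_i\,\big(c\cdot v(x_i)\big)\,K_\sigma(\cdot-x_i)E,\qquad\alpha_i\in\R,
\end{equation}
is realizable on every ball of $\cH$.

\subsection{Polynomial maps}

\begin{lem}\label{relay}
Let $y_j$, $z_l$ be finitely many distinct points of $D$. Let $M^j\in\Sy\setminus\{0\}$ and $w_{lj}\in\R^3$. For all small $\sigma$, some linear layer \eqref{linlayer} maps each $K_\sigma(\cdot-y_j)M^j$ to a field whose value at $z_l$ is $w_{lj}$, for all $l$.
\end{lem}
\begin{proof}
It suffices to show that the arrays
\[
\Big(\big(c\cdot K_0(x-y_j)M^j\big)\,K_0(z_l-x)E\Big)_{l,j}
\]
span the space of all arrays, as $x$ ranges over $D$ minus the given points. Finitely many of them then form a basis, and this persists when $K_0$ is replaced by $K_\sigma$.

Suppose that
\[
\sum_{l,j}\big(c\cdot K_0(x-y_j)M^j\big)\big(w_{lj}\cdot K_0(z_l-x)E\big)\equiv0 .
\]
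The $(l,j)$ term is a rational function of $x$ times $|x-y_j|\,|x-z_l|$. The polynomials $|x-y_j|^2$ and $|x-z_l|^2$ are distinct and irreducible. So these products of square roots are linearly independent over the rational functions. Every term therefore vanishes, and $w_{lj}=0$ by \eqref{nonzero}.
\end{proof}

\begin{prop}\label{poly}
Let $\Lambda v=(c\cdot v(x_i))_{i\le I}$, where the $x_i\in D$ are distinct. Let $P:\R^I\to\R^n$ be a polynomial map with $P(0)=0$, and let $y_1,\dots,y_n\in D$ be distinct. There is a map $T:\cH\to\cH$, realizable on every ball in an arbitrarily short time, such that $T(v)(y_j)=P_j(\Lambda v)\,h_*$ for all $j$.
\end{prop}
\begin{proof}
Call a polynomial map $P$ \emph{computable} if there are distinct points $y'_j$ and matrices $M^j\ne0$ such that, for all small $\sigma$, the map
\[
v\longmapsto\sum_jP_j(\Lambda v)\,K_\sigma(\cdot-y'_j)M^j
\]
is realizable on every ball in time $O(\sigma)$. The identity is computable, by \eqref{linlayer}.

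Let $P$ be computable, and let $\alpha_l$ and $\beta_l$ be finitely many linear forms in its components. Choose new distinct points $z_l$ and $z_l'$. By Lemma \ref{relay}, a linear layer produces the values $\eps^2\alpha_lh_*$ at $z_l$ and $\eps\beta_lh_*$ at $z'_l$. Follow it by a layer with one gate $g_*$ at each $z_l$, and two gates $g_*$ of opposite signs at each $z_l'$. Divide the output by $\eps^2$ and let $\eps\to0$. The limit is
\[
\sum_l\alpha_l\,K_\sigma(\cdot-z_l)M_1+\sum_l2\beta_l^2\,K_\sigma(\cdot-z_l')M_2 .
\]
So $(\alpha_l,\beta_l^2)_l$ is computable, at points of our choice. By polarization and induction on the degree, every polynomial map without constant term is computable. A last application of Lemma \ref{relay} gives $T$.
\end{proof}

\section{Resolution of random recursions by Navier--Stokes flows}\label{main}

Let $Q_k=[0,1]^{n_k}$ with $n_k\ge1$ for $k\ge0$, and let $F_k:Q_k\times\R^2\to Q_{k-1}$ be continuous for $k\ge1$. Given a sequence $(\xi_k)$ in $\R^2$, an \emph{orbit} is a sequence $(x_k)\in\prod Q_k$ such that
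\begin{equation}\label{rec}
x_{k-1}=F_k(x_k,\xi_k)\qquad\text{for all }k\ge1 .
\end{equation}
Orbits carry the product topology, and solutions carry the topology of $L^2_{t,x}$. Put $T_k=2^{-k}$.

\begin{thm}\label{iso}
There exist
\begin{itemize}
\item a force $f\in C^\infty((0,1]\times\R^3)$ with arbitrarily small $L^1L^2$ norm, supported in $\overline D$;
\item a divergence-free $B\in C^\infty([0,1]\times\R^3)$, supported in $\overline D$;
\item functions $b_k\in C_c^\infty((T_k,T_{k-1});\R^2)$ with $L^2$-orthonormal components,
\end{itemize}
for which the following holds. For a continuous path $W$, put
\[
\xi_k=\int_0^1b_k\,dW,\qquad\tau(W)=1\wedge\inf\Big\{t:\ \Big|\int_0^tb_k\,dW\Big|\ge k\ \text{ for some }k\Big\}.
\]
Whenever $\tau(W)>0$:
\begin{enumerate}
\item Every Leray--Hopf solution of \eqref{SNS} on $[0,\tau]$ with $u_0=0$ is strong on $(0,\tau]$.
\item There is a homeomorphism $\Psi_W$ from the set of orbits of \eqref{rec} onto the set of all these solutions. Both $\Psi_W$ and its inverse are jointly Borel.
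\item Let $W$ be adapted to a complete filtration $(\cF_t)$, and let $(x_k)$ be a random orbit. Then $\Psi_W(x)$, stopped at $\tau$, is adapted if and only if each $x_k$ is $\cF_{T_k}$-measurable.
\end{enumerate}
\end{thm}

Note that $\tau(0)=1$. By the Borel--Cantelli lemma, $\tau>0$ almost surely when $W$ is any multiple of a Wiener process.

\subsection{An estimate for all Leray--Hopf solutions}

A layer at scale $\ell$ emits a signal of size $\ell^3$. The next lemma says that no Leray--Hopf solution can be much larger than this, whatever happened to it earlier. Its proof uses the Fourier splitting method of Schonbek and Wiegner \cite{Sc,Wi}.

\begin{lem}\label{capture}
Given $n$ and $\sigma>0$, there is $R$ such that the following holds for all small $\ell$. Let $t_0+\sigma\le t_1\le1$, and let $f=f[\bar u]$, where $\bar u$ is smooth for $t>0$ and vanishes at a sequence of times tending to zero. Assume that:
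\begin{itemize}
\item on $[t_0,t_1]$, $\bar u$ is a layer of $n$ gates $g_*$ at scale $\ell$, started at $t_0$;
\item $\|f\|_{L^1(0,t_0;L^2)}\le\ell^3$;
\item $\|z(t)\|_{\cH}\le\ell^3$ on $[0,t_1]$, and $z$ is constant on $[t_0,t_1]$.
\end{itemize}
Then every Leray--Hopf solution with $u_0=0$ is strong near $t_1$, and $\|u(t_1)\|_{\cH}\le R\ell^3$.
\end{lem}
\begin{proof}
By the energy inequality, $\|u\|_2+\|\bar u\|_2$ is at most $C\ell^3$ before $t_0$, and at most $C\ell^{1/2}$ afterwards. Put
\[
\mathcal E(r)=\|u(t_0+r)\|_2^2,\qquad A(r)=\ell^3+\int_0^r\mathcal E,\qquad r_0=e^{s_*}\ell^2 .
\]
Let $\zeta(t)=\int_0^te^{(t-t')\Delta}dz(t')$, so that $\|\zeta\|_2\le C\ell^3$. For $r\ge r_0$ the field $\bar u$ vanishes, and Duhamel's formula gives
\[
(u-\zeta)(t)=-\int_0^tK_{t-t'}*(u\otimes u-\bar u\otimes\bar u)\,dt',\qquad t=t_0+r .
\]
Hence $|\hat u-\hat\zeta|\le C|\xi|A(r)$.

For $r>r_0$ we also have $\mathcal E'\le-2\|\nabla u\|_2^2$ in the sense of distributions. Splitting the frequencies at $|\xi|^2=3/(2r)$ gives
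\[
(r^3\mathcal E)'\le Cr^{-1/2}A^2+Cr^2\ell^6 .
\]
Since $r_0^3\mathcal E(r_0)\le C\ell^7$, $A\ge\ell^3$ and $r_0\le r\le1$, it follows that
\[
\mathcal E(r)\le Cr^{-5/2}A(r)^2\qquad\text{for almost every }r\ge r_0 .
\]
Starting from $A\le C\ell r$, we obtain successively $A\le C\ell^2r^{1/2}$, then $A\le C\ell^3$, and finally $\mathcal E\le C\ell^6r^{-5/2}$.

Consequently there is a time in $[t_1-\sigma/2,t_1-\sigma/4]$ from which the energy inequality holds and at which $\|u\|_{H^1}\le C\ell^3$. Weak--strong uniqueness and small-data theory conclude the proof.
\end{proof}

\subsection{Construction of the force and the noise}

By compactness, \eqref{rec} has an orbit when all $\xi_k=0$. After translating the cubes, we may assume that $0\in Q_k\subset[-1,1]^{n_k}$ and $F_k(0,0)=0$.

Fix $r_1>0$ so small that $x\mapsto g_*(r_1xh_*)$ is injective on $[-2,2]$ and $4r_1|h_*|\le r$. Fix distinct points $y_1,y_2,\ldots\in D$. We encode $x=(x^j)\in Q_k$ by
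\[
\iota_k(x)=\sum_{j\le n_k}K_{T_k/2}(\cdot-y_j)\,g_*(r_1x^jh_*)\in\cH .
\]
Let $R_k$ be the constant of Lemma \ref{capture} for $n=n_k$ and $\sigma=T_k/4$. Enlarge it so that the ball $\cB_k=\{\|v\|_\cH\le R_k\}$ contains the unit neighborhood of $\iota_k(Q_k)$.

Fix divergence-free $\varphi_1,\varphi_2\in C_c^\infty(\frac12D)$ such that $c\cdot\varphi_1$ and $c\cdot\varphi_2$ are linearly independent. Write $\xi\cdot\varphi=\xi^1\varphi_1+\xi^2\varphi_2$.

The analytic function $\sum_jc\cdot K_t(\cdot-y_j)M^j$ vanishes only if all $M^j=0$. This follows from the Fourier transform and \eqref{nonzero}, since distinct exponentials are independent over the rational functions. Hence there is a finite family of evaluations $\Lambda_kv=(c\cdot v(x_i))_i$ for which
\[
(x,\xi)\longmapsto\Lambda_k(\iota_kx+\xi\cdot\varphi)
\]
is injective. By Tietze's theorem, there is a continuous map $\tilde F_k$ with values in $Q_{k-1}$ such that
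\[
\tilde F_k\big(\Lambda_k(\iota_kx+\xi\cdot\varphi)\big)=F_k(x,\xi)\qquad\text{for }x\in Q_k,\ |\xi|\le k .
\]

\emph{Stage $k$} occupies the interval $[T_k,T_{k-1}]$. It depends on an accuracy $\eps_k$ and on two amplitudes $\delta_k$ and $\delta_{k-1}$. It has three parts.
\begin{enumerate}
\item A short burst of noise $B=\delta_k\,b_k(t)\cdot\varphi$, with $f=0$. We call it \emph{admissible} if $|\int_0^tb_k\,dW|<k$ throughout.
\item A short realization of the map $T$ of Proposition \ref{poly}, with $\Lambda=\Lambda_k$. Here $P/r_1$ approximates $\tilde F_k$ on a large ball, which is possible since $\tilde F_k(0)=0$.
\item A final layer of gates $g_*$ at $y_1,\dots,y_{n_{k-1}}$, at scale $\delta_{k-1}^{1/3}$, followed by free evolution until $T_{k-1}$.
\end{enumerate}
There is no noise in parts (2) and (3).

Suppose that $u(T_k)=\delta_kv$ with $v\in\cB_k$, and that the burst is admissible and has length $\eta$. At the end of the burst,
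\[
\delta_k^{-1}u=e^{\eta\Delta}v+\xi_k\cdot\varphi+O(\eta)+O(\delta_k)\qquad\text{in }\cH,
\]
with constants depending on $k$. As $\eta\to0$, $e^{\eta\Delta}v\to v$ uniformly on the compact set $\iota_k(Q_k)$. When parts (1) and (2) are short, part (3) lasts nearly $T_{k-1}/2$.

Propositions \ref{layer} and \ref{poly} now give the following. For each $\eps_k\le1$ and all sufficiently small $\delta_{k-1}$, there is $L_k\geq1$ such that, for some arbitrarily small values of $\delta_k$, stage $k$ can be built with a strong solution for every $v\in\cB_k$. For every admissible burst, the map $\Phi_k:v\mapsto\delta_{k-1}^{-1}u(T_{k-1})$ satisfies:
\begin{enumerate}
\item[(a)] $\Phi_k:\cB_k\to\cB_{k-1}$ is $L_k$-Lipschitz;
\item[(b)] $\Phi_k(\cB_k)$ lies within $\eps_k$ of $\iota_{k-1}(Q_{k-1})$;
\item[(c)] $\|\Phi_k(\iota_kx)-\iota_{k-1}F_k(x,\xi_k)\|_\cH\le\eps_k$ for $x\in Q_k$.
\end{enumerate}
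The $L^1L^2$ norm of the force in part (2) can be made as small as we wish after $\delta_{k-1}$ is chosen. It is essential that $L_k$ does not depend on $\delta_k$.

We choose the parameters by induction on $k$. Give $Q_k$ the metric $\|\iota_kx-\iota_kx'\|_\cH$, and write
\[
\Phi_{i,k}=\Phi_{i+1}\circ\dots\circ\Phi_k,\qquad F_{i,k}=F_{i+1}(\cdot,\xi_{i+1})\circ\dots\circ F_k(\cdot,\xi_k).
\]
For $i\le k$ and admissible bursts, these maps have a common modulus of continuity $\mu_k$, with $\mu_k(\rho)\ge\rho$. It depends only on $L_1,\dots,L_k$ and $F_1,\dots,F_k$. Starting from $\eps_0=L_0=1$, choose $\eta_k>0$ and then $\eps_{k+1}>0$ such that
\begin{equation}\label{choice}
\mu_k(2\eta_k)\le2^{-k},\qquad\mu_k(3\eps_{k+1})\le2^{-k-2}\min_{i\le k}\eta_i,\qquad L_k\eps_{k+1}\le\eps_k .
\end{equation}
Next choose $b_{k+1}$ and the maps to be realized in stage $k+1$. Only then choose $\delta_k$, among the values allowed by stage $k$, small enough for stage $k+1$.

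Take each $\delta_k$, and the force in each part (2), small enough. Then $B$ is smooth up to $t=0$, $\|f\|_{L^1L^2}$ is as small as desired, and $R_k\delta_k\to0$. Moreover, Lemma \ref{capture} applies with $t_1=T_k$ and $\ell^3=\delta_k$ whenever $T_k\le\tau$.

\subsection{End of proof of Theorem \ref{iso}}

Fix $W$ with $\tau>0$. We consider only indices with $T_k\le\tau$, since an orbit is determined by its terms of large index.

Let $u$ be a Leray--Hopf solution. By Lemma \ref{capture}, $v_k=\delta_k^{-1}u(T_k)$ lies in $\cB_k$, and $u$ is strong near $T_k$. By weak--strong uniqueness, $u$ is strong on $(0,\tau]$ and $v_{k-1}=\Phi_k(v_k)$. This proves (1).

Conversely, a sequence $v_k\in\cB_k$ with $v_{k-1}=\Phi_k(v_k)$ defines a strong solution on $(0,\tau]$. Since $\|u(T_k)\|_2\to0$, it satisfies the energy equality from time zero. So the solutions correspond exactly to these sequences. By the energy inequality they are uniformly small near $t=0$, so a solution depends continuously on its sequence.

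Say that $(v_k)$ and an orbit $(x_k)$ are \emph{related} if $\|v_k-\iota_kx_k\|_\cH\le\eta_k$ for all $k$. By the first inequality in \eqref{choice}, each is related to at most one partner.

Given an orbit, (c) shows that
\[
\|\Phi_{i,k+1}(\iota_{k+1}x_{k+1})-\Phi_{i,k}(\iota_kx_k)\|_\cH\le\mu_k(\eps_{k+1})\le2^{-k-2}\eta_i .
\]
So the limits
\begin{equation}\label{lim}
v_i=\lim_{k\to\infty}\Phi_{i,k}(\iota_kx_k)
\end{equation}
exist, uniformly in the orbit and in the admissible noise. They define a related sequence.

Given $(v_k)$, use (b) to choose $\tilde x_k\in Q_k$, as a Borel function of $v_k$, with $\|v_k-\iota_k\tilde x_k\|_\cH\le\eps_{k+1}$. By (a) and (c), the distance from $\tilde x_k$ to $F_{k+1}(\tilde x_{k+1},\xi_{k+1})$ is at most
\[
2\eps_{k+1}+L_{k+1}\eps_{k+2}\le3\eps_{k+1}.
\]
By \eqref{choice}, $x_i=\lim_kF_{i,k}(\tilde x_k)$ exists and lies within $\eta_i/2$ of $\tilde x_i$. It defines a related orbit.

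The relation is therefore a bijection $\Psi_W$. It is continuous by \eqref{lim}, and the set of orbits is compact, so it is a homeomorphism. The two limit formulas are Borel. They show that $(x_j)_{j\ge k}$ and $(v_j)_{j\ge k}$ determine each other, given $W$ on $[0,T_k]$. Finally, for $t\ge T_k$, $u(t)$ is a Borel function of $v_k$ and of $W$ on $[0,t]$. This proves (2) and (3). \qed

\section{Application to the deterministic equations}\label{appdet}

\begin{thm}\label{det}
For a topological space $K$, the following are equivalent.
\begin{enumerate}
\item $K$ is a cell-like compact metrizable space.
\item For some $u_0\in L^2_\sigma$ and $f\in L^1(0,1;L^2)$, $K$ is homeomorphic to the set of all suitable Leray--Hopf solutions of \eqref{SNS} on $[0,1]$ with $B=0$.
\end{enumerate}
In (2) one can take $u_0=0$, and $f$ compactly supported, smooth for $t>0$ and arbitrarily small in $L^1L^2$, in such a way that all Leray--Hopf solutions are suitable and smooth for $t>0$.
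\end{thm}

\begin{proof}
Assume (1). We recall why $K$ is an inverse limit of cubes. Embed it in the Hilbert cube as a decreasing intersection of neighborhoods $N_k\times[0,1]^\infty$, where $N_k\subset[0,1]^{n_k}$ is a compact polyhedron and $n_k$ increases to infinity. Then $K$ is the inverse limit of the projections $N_k\to N_{k-1}$.

Since $K$ is cell-like, these projections are null-homotopic after passing to a subsequence. By the homotopy extension theorem, they extend to maps $F_k^0:[0,1]^{n_k}\to N_{k-1}$. The orbits of $x_{k-1}=F_k^0(x_k)$ form a copy of $K$. Apply Theorem \ref{iso} with $F_k=F_k^0$ and $W=0$. The solutions are smooth for $t>0$, hence suitable.

Assume (2), and let $\mathcal S\subset L^2((0,1)\times\R^3)$ be the solution set. We adapt Aronszajn's argument. Let $\rho_\eta$ be a non-negative even mollifier. For $u\in\mathcal S$ and $\theta\in[0,1]$, let $u^{\eta,\theta}$ equal $u$ on $[0,\theta]$. For $t>\theta$, let it be the solution of Leray's regularized system
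\[
\partial_tw-\Delta w+\PP\big((\rho_\eta*w)\cdot\nabla w\big)=\PP f,\qquad w(\theta)=\rho_\eta*u(\theta).
\]
The jump at $\theta$ is $O(\eta)$ in $H^{-1}$, and it does not increase the energy. For $\chi\ge0$, Jensen's inequality gives
\[
\int|\rho_\eta*u(\theta)|^2\chi\le\int|u(\theta)|^2\chi+C\eta\|\nabla\chi\|_\infty .
\]
So $u^{\eta,\theta}$ satisfies the global energy inequality. It also satisfies the local one, with the transport velocity mollified after $\theta$, up to an error $O(\eta)$. In particular, Leray's estimate of the energy outside large balls holds uniformly in $u$, $\eta$, $\theta$ and $t$.

Leray's compactness argument \cite{LR} therefore applies to any sequence $u_n^{\eta_n,\theta_n}$ with $\eta_n\to0$. A subsequence converges in $L^2_{t,x}\cap L^3_{t,x}$ to an element of $\mathcal S$. Taking $\theta_n=1$ shows that $\mathcal S$ is compact. In general, it shows that any neighborhood of $\mathcal S$ contains all the $u^{\eta,\theta}$ once $\eta$ is small.

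The map $(u,\theta)\mapsto u(\theta)$ is continuous into weak $L^2$, because $\mathcal S$ is equicontinuous in $H^{-3}$. By the uniform tail estimate, $(u,\theta)\mapsto\rho_\eta*u(\theta)$ is then continuous into strong $L^2$. Hence $(u,\theta)\mapsto u^{\eta,\theta}$ is continuous. It is the inclusion for $\theta=1$ and is constant for $\theta=0$. Thus $\mathcal S$ is cell-like.
\end{proof}

\begin{ex}
The set of all Leray--Hopf solutions starting from rest can be an arc, a ball of any dimension, or the Hilbert cube. It can also be the pseudo-arc. In that case it is connected, but no two solutions can be joined by a path of solutions. The suitable solutions never form a circle, or a finite set with more than one element.
\end{ex}

\section{Application to equations with additive noise}\label{appsto}

Let $f$, $B$ and $\tau$ be as in Theorem \ref{iso}, and let $\eps\ne0$. A \emph{martingale solution} for the noise $\eps B$ consists of a filtered probability space, a Wiener process $W$ for this filtration, and an adapted process $u$. Almost every path of $u$ must be a Leray--Hopf solution on $[0,\tau(\eps W)]$ with $u_0=0$. Let $\mathcal M_\eps$ be the convex set of laws of $(W,u\mathbf 1_{[0,\tau]})$ on $C[0,1]\times L^2_{t,x}$, with the weak topology.

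\begin{thm}\label{sto}
Let $K$ be a cell-like compact metrizable space, and let $\Sigma$ be a metrizable Choquet simplex. There are $f$ and $B$ as in Theorem \ref{iso} such that:
\begin{enumerate}
\item without noise, the set of Leray--Hopf solutions on $[0,1]$ with $u_0=0$ is homeomorphic to $K$;
\item for every $\eps\ne0$, the set $\mathcal M_\eps$ is affinely homeomorphic to $\Sigma$.
\end{enumerate}
\end{thm}

\begin{proof}
By a theorem of Lazar and Lindenstrauss \cite{LL}, $\Sigma$ is an inverse limit of finite-dimensional simplices under affine maps. So there are stochastic matrices $P_k$, of size $m_k\times m_{k-1}$, such that $\Sigma$ is the set of sequences $\nu=(\nu_k)$ of probability vectors with $\nu_{k-1}=\nu_kP_k$.

Let $Q_k$ and $F_k^0$ represent $K$, as in the proof of Theorem \ref{det}. Mark points $p_{k,1},\dots,p_{k,m_k}$ of $Q_k$ whose first coordinates satisfy $1+(m_k-1)p_{k,i}^1=i$. For $\theta\in[0,1)$, let $\Theta_k(i,\theta)$ be a step function of $\theta$ whose law under Lebesgue measure is $P_k(i,\cdot)$. Put
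\[
F_k^*(x,\theta)=p_{k-1,j},\qquad j=\Theta_k\big(\lfloor1+(m_k-1)x^1+\theta\rfloor,\ \theta\big).
\]
On the marked points this is the Markov chain with matrices $P_k$. The discontinuities of $F_k^*$ lie on finitely many hyperplanes transverse to the $\theta$-direction. Smoothing in $\theta$ gives a continuous map $F_k^1$ on $Q_k\times\R/\mathbb Z$ which, for each $x$, differs from $F_k^*(x,\cdot)$ on a set of measure at most $k^{-2}$.

Let $2\pi\theta(\xi)$ be the polar angle of $\xi$, and put $\chi_k(\xi)=\min(1,k|\xi|)$. Apply Theorem \ref{iso} to
\[
F_k(x,\xi)=\big(1-\chi_k(\xi)\big)F_k^0(x)+\chi_k(\xi)\,F_k^1(x,\theta(\xi)).
\]
Taking $W=0$ gives (1).

Now drive the equation by $\eps W$. The variables $\xi_k$ are isotropic Gaussians, and $\xi_k$ is independent of $\cF_{T_k}$. So $\theta_k=\theta(\xi_k)$ is uniform. For any $\cF_{T_k}$-measurable $x_k$, the probability that $F_k(x_k,\xi_k)\ne F_k^*(x_k,\theta_k)$ is at most $C_\eps k^{-2}$.

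By the Borel--Cantelli lemma, every adapted orbit $x$ of $F$ agrees for all large $k$ with a unique adapted orbit $x^*$ of $F^*$, and conversely. Together with Theorem \ref{iso}, this identifies $\mathcal M_\eps$ affinely with the set of laws of pairs $(W,x^*)$, where $x^*$ is an adapted orbit of $F^*$.

Such an orbit takes values in the marked points, and the laws $\nu_k$ of the $x_k^*$ form an element $\nu$ of $\Sigma$. Since $x_j^*$ is independent of the increments of $W$ after $T_j$, the vector $\nu_j$ determines the joint law of these increments and of $x_j^*,\dots,x_0^*$. Letting $j\to\infty$, we see that $\nu$ determines the law of $(W,x^*)$.

Conversely, for any $\nu\in\Sigma$ these joint laws are consistent as $j$ varies. Kolmogorov's theorem yields a pair $(W,x^*)$. For the filtration generated by $W$ up to time $t$ and by the $x_k^*$ with $T_k\le t$, the process $W$ is a Wiener process. We have obtained an affine bijection from $\Sigma$ onto $\mathcal M_\eps$.

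It remains to prove continuity. Run the equation from the value $\delta_j\iota_j(x_j^*)$ at time $T_j$. By \eqref{lim} and the bound $C_\eps k^{-2}$, the result converges to $u$ in probability as $j\to\infty$, uniformly in $\nu$. It is a fixed Borel function of $x_j^*$ and of the increments of $W$ after $T_j$. Its joint law with these increments is therefore continuous in $\nu_j$. So the bijection is continuous, and it is a homeomorphism because $\Sigma$ is compact.
\end{proof}

\begin{ex}[Noise restores uniqueness]
Take for $K$ the Hilbert cube, and take all $m_k=1$. The deterministic problem has an infinite-dimensional family of Leray--Hopf solutions. For every $\eps\ne0$ there is exactly one adapted orbit, on any stochastic basis. So the stochastic problem has a pathwise unique solution on $[0,\tau]$, and this solution is adapted to the filtration of $W$.
\end{ex}

\begin{ex}[Noise destroys uniqueness]
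Take for $K$ a point, and for $\Sigma$ any non-trivial simplex. The deterministic problem has a unique Leray--Hopf solution, which is smooth for $t>0$. Yet uniqueness in law fails for every $\eps\neq0$.
\end{ex}

\begin{ex}[Finitely many adapted solutions]
Let every $P_k$ be the identity matrix of size $N$. The index of $x_k^*$ does not depend on $k$, so it is measurable with respect to $\bigcap_k\cF_{T_k}$. On the filtration of $W$ it is deterministic, by Blumenthal's law. There are then exactly $N$ adapted Leray--Hopf solutions on $[0,\tau]$. Any functional on the corresponding It\^o space whose zeros are these solutions, as in the program of \cite{BG}, has exactly $N$ zeros. By Theorem \ref{det}, for $N\ge2$ this has no deterministic counterpart among suitable solutions.
\end{ex}

\end{document}
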